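\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Restricted families of projections at the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A78 (Primary); 28A80, 42B25 (Secondary).}

\begin{document}

\begin{abstract}
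We study projections onto the osculating $k$-planes of a non-degenerate curve in $\R^n$. Sets of dimension greater than $k$ are known to have projections of positive measure almost surely. We find the exact threshold on the logarithmic scale: positive Hausdorff measure for the gauge $r^k(\log 1/r)^{-b}$ is sufficient if and only if $b>k(n-k)$. In particular, the classical capacity criterion fails whenever $n\ge3$. Sufficiency follows from an $L^q$ estimate with no loss in the scale, which also holds for non-linear families. As an application, the $\delta$-neighbourhood of a planar set containing a circle of every radius in $[1,2]$ has area $\gtrsim_\eps(\log1/\delta)^{-2-\eps}$. This improves Wolff's bound $\delta^\eps$, and the exponent $2$ is sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The projection theorems of Marstrand \cite{Mar} and Mattila \cite{Mat} are usually quoted as statements about Hausdorff dimension. The potential theoretic proof, which goes back to Kaufman \cite{Ka}, gives something finer. If a compact set $E\subset\R^n$ supports a measure with finite $k$-energy, then its projection onto almost every $k$-plane has positive measure. Write
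\[ h_b(r):=r^k(\log 1/r)^{-b}. \]
By Frostman's lemma, the hypothesis holds if $\cH^{h_b}(E)>0$ for some $b>1$. So the classical theory reaches well into the class of sets of dimension exactly $k$.

In 2013, F\"assler and Orponen \cite{FO} asked what happens in $\R^3$ when only a curve of projections is available. They noticed that Kaufman's integrals diverge along certain \emph{bad lines}, on which the projections vanish to high order in the parameter. They conjectured that dimension is nevertheless preserved if the curve is non-degenerate.

The conjecture is now a theorem. For lines it was proved by K\"aenm\"aki, Orponen and Venieri \cite{KOV} in a special case, and in general by Pramanik, Yang and Zahl \cite{PYZ} and by Gan, Guth and Maldague \cite{GGM}. For planes it was proved by Gan, Guo, Guth, Harris, Maldague and Wang \cite{GGGHMW}. Gan, Guo and Wang \cite{GGW} extended it to $k$-planes in $\R^n$. Sets of dimension greater than $k$ have projections of positive measure by \cite{GGGHMW} and Harris \cite{Ha} in $\R^3$, and by Jeon and Oh \cite{JO} in general. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} have recently proved dimension theorems for fractal families of projections.

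All these arguments lose a factor $\delta^{-\eps}$ at scale $\delta$, so they cannot produce positive measure from a set of dimension $k$. They leave open whether the bad lines are a real obstruction or only a defect of Kaufman's method. We show that they are real, and we determine what they cost. Throughout the paper,
\[ 1\le k<n\qquad\text{and}\qquad \beta:=k(n-k). \]

\begin{definition}[Non-degenerate families]\label{d:family}
Let $F\colon[0,1]\times\R^n\to\R$ be continuous, and Lipschitz in the second variable. For a function $x$, write $j_tx:=(x(t),\dot x(t),\dots,x^{(n-1)}(t))$. We identify the solutions of $x^{(n)}(t)=F(t,j_tx)$ with the points $j_0x\in\R^n$. The maps
\[ \pi_t\colon\R^n\to\R^k,\qquad \pi_t(x):=(x(t),\dots,x^{(k-1)}(t)),\qquad t\in[0,1], \]
form a \emph{non-degenerate family of projections}. The family is \emph{linear} if $F$ is linear in the second variable.
\end{definition}

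\begin{remark}
Let $\gamma$ be a $C^n$ curve in $\R^n$ with $\det(\gamma,\dots,\gamma^{(n-1)})\neq0$. The functions $t\mapsto\gamma(t)\cdot x$ are the solutions of a linear equation as above. Up to linear isomorphisms, $\pi_t$ is then the orthogonal projection onto the span of $\gamma(t),\dots,\gamma^{(k-1)}(t)$. This is the setting of \cite{GGW,JO}.

The lines of \cite{FO} are the case $(n,k)=(3,1)$. Their planes $\gamma(t)^\perp$ are the case $(3,2)$ for the curve $\gamma\times\dot\gamma$, which is $C^3$ and non-degenerate when normalised and parametrised by arc length. In both cases $\beta=2$.
\end{remark}

\subsection{Estimates for general sets}

Our first main result is the following.

\begin{thm}\label{main1}
Let $(\pi_t)$ be a non-degenerate family of projections.
\begin{itemize}
\item[(a)] If $E\subset\R^n$ is analytic and $\cH^{h_b}(E)>0$ for some $b>\beta$, then $|\pi_t(E)|>0$ for almost every $t$.
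\item[(b)] If the family is linear, there are an interval $I$ and a compact set $E$ with $\cH^{h_\beta}(E)>0$ such that $|\pi_t(E)|=0$ for every $t\in I$. If $n\ge3$, the set $E$ supports a measure with finite $k$-energy.
\end{itemize}
\end{thm}

Part (a) comes from an inequality which treats all scales at once.

\begin{thm}\label{main2}
Let $\mu$ be a finite measure on $\R^n$ whose support has diameter at most one, and put
\[ \eps_j:=\sup\{\mu(B(x,r))/r^k:x\in\R^n,\ 0<r\le2^{-j}\}. \]
If $0<p<1/\beta$, then
\[ \int_0^1\|\pi_{t\sharp}\mu\|_{L^{1+p}}^{1+p}\,dt\lesssim_p\|\mu\|\sum_{j\ge0}\eps_j^p. \]
In particular, $\pi_{t\sharp}\mu$ is absolutely continuous for almost every $t$ if the sum is finite.
\end{thm}

To deduce Theorem \ref{main1}(a), use Frostman's lemma \cite{Ca} to find a measure on $E$ with $\eps_j\lesssim(j+1)^{-b}$, and take $1/b<p<1/\beta$. For linear families, part (b) shows that Theorem \ref{main2} fails for $p\geq 1/\beta+\eps$, for any $\eps>0$. We do not settle the endpoint $p=1/\beta$.

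\subsection{Circles of every radius}

For $r\in[1,2]$, let $M_\delta f(r)$ be the largest average of $|f|$ over the $\delta$-neighbourhood of a circle of radius $r$ in $\R^2$. Wolff \cite{Wo} proved that $\|M_\delta\|_{L^q\to L^q}\lesssim_\eps\delta^{-\eps}$ for $q\ge3$. So the $\delta$-neighbourhood of a set containing a circle of every radius in $[1,2]$ has area $\gtrsim_\eps\delta^\eps$.

In the other direction, Kolasa and Wolff \cite{KW} constructed, for each $\delta$, an example where the area is $\lesssim(\log\log1/\delta)^2(\log1/\delta)^{-2}$. Yang and Zhong \cite{YZ} removed the double logarithm for parabolas. We show that the exponent $2$ in these examples is the true one.

\begin{cor}\label{cor1}
For $q>3$, $\eps>0$ and $0<\delta<1/2$,
\[ \|M_\delta\|_{L^q(\R^2)\to L^q[1,2]}\lesssim_{q,\eps}(\log1/\delta)^{2/q+\eps}. \]
In particular, if $K\subset\R^2$ contains a circle of every radius in $[1,2]$, then the $\delta$-neighbourhood of $K$ has area $\gtrsim_\eps(\log1/\delta)^{-2-\eps}$.
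\end{cor}

\subsubsection{Notation}
Constants in $\lesssim$ and $\sim$ may depend on $n$ and on the Lipschitz constant of $F$. Other dependence is shown by subscripts. Lebesgue measure is $|\cdot|$, and $\|\mu\|$ is the total mass of $\mu$. Logarithms and entropies are in base $2$. The left endpoint of an interval $J$ is $t_J$.

\section{Acknowledgements}

Several ideas below come from other work. Branching functions of several scale parameters were used by Cohen, Pohoata and Zakharov \cite{CPZ}. The step from monotonicity to a local product structure is modelled on the high entropy method of Einsiedler and Katok \cite{EK}. Inequality \eqref{kinetic} is a kinetic formulation in the sense of Lions, Perthame and Tadmor \cite{LPT}, and we exploit it by Tartar's argument \cite{Ta}. The frequency decomposition in the appendix is in the spirit of \cite{BGHS,GGW}. For $k=1$, Proposition \ref{p:loss} is essentially the maximal estimate of \cite{Wo,PYZ,Za}. The example in Section \ref{s:example} is a Venetian blind construction related to those in \cite{KW,YZ}.

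\section{General sets}\label{s:general}

In this section we prove Theorem \ref{main2}, assuming two estimates at a single scale.

The substitution $x\mapsto(x-x_0)/R$ turns a non-degenerate family into another one with the same Lipschitz constant. So we may assume that $0$ is a solution. The letter $z$ always stands for a difference of two solutions. It satisfies $|z^{(n)}(t)|\lesssim|j_tz|$, so $|j_tz|\sim|z|$ by Gr\"onwall's inequality. If $0\le a_i-a_{i+1}\le s$ for all $i$, Taylor's formula gives
\begin{equation}\label{taylor}
\max_{i<n}2^{a_i}|z^{(i)}(t)|\sim\max_{i<n}2^{a_i}|z^{(i)}(t')|,\qquad|t-t'|\le2^{-s}.
\end{equation}

\subsection{Bounds with a loss}

Call a measure $\mu$ on $B(0,1)$ \emph{normalised} if $\mu(B(x,r))\le r^k$ for all balls. We write $\Prob$ and $\E$ for the probability measure $\|\mu\|^{-1}d\mu(x)\,dt$ and its expectation.

For a dyadic interval $J\subset[0,1]$ of length $2^{-s}$ and an integer $a$, put
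\[ \|z\|_{J,a}:=\max_{i<n}2^{a+(k-i)s}|z^{(i)}(t_J)|,\qquad v(s,a):=2^{-ka-sk(k+1)/2}. \]
Thus $v(s,a)$ is comparable to the volume of the projection of the box $\{\|z\|_{J,a}\le1\}$ at any time in $J$. Fix a large constant $C_1$. For $t\in J$, define
\[ D_{s,a}(x,t):=\frac{\mu\{y:\|x-y\|_{J,a}\le C_1\}}{v(s,a)}. \]
Define $D^{\tan}_{s,a}(x,t)$ in the same way, but count only those $y$ for which
\[ \max_{k<i<n}2^{a+(k-i)s}|(x-y)^{(i)}(t_J)|\ge1/C_1. \]
These are the points of the box which lie far from $x$ in a bad direction.

\begin{proposition}\label{p:loss}
If $\mu$ is normalised, then $\E D_{s,a}^{1/\beta}\lesssim_\eps2^{\eps(s+|a|)}$ for every $\eps>0$.
\end{proposition}

\begin{proposition}\label{p:gain}
There is $\kappa>0$ such that $\E\min\{D^{\tan}_{s,a},1\}\lesssim2^{-\kappa s}$ whenever $\mu$ is normalised and $|a|\le ns$.
\end{proposition}

Both are proved in Section \ref{s:entropy}.

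\subsection{Beyond these bounds}

Proposition \ref{p:loss} cannot have a power gain, because the points nearest to $x$ may already make $D_{s,a}\sim1$. Proposition \ref{p:gain} says that a gain appears once those points are left out. This is what removes the loss.

\subsubsection{Proof of Theorem \ref{main2}: a sketch}
The density of $\pi_{t\sharp}\mu$ at $\pi_t(x)$ counts the points $y$ with $\pi_t(y)=\pi_t(x)$. We sort these collisions by $|x-y|$, and show that each dyadic distance contributes at most $\eps_j^p$ to the $p$th moment.

At a fixed distance, we sort the collisions again by how close to tangential they are. Each class becomes transversal after a rescaling. Transversal collisions can be counted at a coarse resolution with a small error. At the coarse resolution, Proposition \ref{p:gain} makes the sum over the classes converge, and Proposition \ref{p:loss} gives the right moment.

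\subsection{Proof of Theorem \ref{main2}: the details}\label{s:details}

Mollifying $\mu$ does not increase the numbers $\eps_j$. By lower semicontinuity, we may therefore assume that $\mu$ has a bounded density. Then so does its image under $j_t$, and the density of $\pi_{t\sharp}\mu$ is an integral over the fibres of $\pi_t$. Let $m(x,t)$ be the part of this integral, at the point $\pi_t(x)$, which comes from those $y$ with $|x-y|\ge1/4$.

\begin{proposition}\label{p:far}
If $\mu$ is normalised and $0<p<1/\beta$, then $\E m^p\lesssim_p1$.
\end{proposition}

This implies the theorem. Indeed, write the density at $\pi_t(x)$ as $\sum_jm_j(x,t)$, where $m_j$ comes from $2^{-j-1}<|x-y|\le2^{-j}$. Cover the support of $\mu$ by balls $B$ of radius $2^{-j}$ whose doubles have bounded overlap. After rescaling and division by a multiple of $\eps_j$, the measure $\mu|_{2B}$ is normalised. So $\int_B\int m_j^p\,dt\,d\mu\lesssim\eps_j^p\mu(2B)$. Since $p<1$,
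\[ \int\|\pi_{t\sharp}\mu\|_{1+p}^{1+p}\,dt=\iint\Big(\sum_jm_j\Big)^pd\mu\,dt\lesssim\|\mu\|\sum_j\eps_j^p. \]

We turn to the proof of Proposition \ref{p:far}. Fix a small $c_0>0$ and a large integer $s_0$. Suppose that $z=x-y$ satisfies $|z|\ge1/4$, $\pi_t(x)=\pi_t(y)$ and $z^{(k)}(t)\ne0$. The last condition holds for almost every $y$ in the fibre. The \emph{type} of this collision is the pair $(s,a)$, where $2^{-a-1}<|z^{(k)}(t)|\le2^{-a}$ and $s\ge s_0$ is the least integer with
\[ |z^{(i)}(t)|\le c_02^{(i-k)s}|z^{(k)}(t)|,\qquad k<i<n. \]
Since $|z|\sim1$, we have $|a|\le ns$.

Fix a type. For each dyadic $J$ of length $2^{-s}$, divide $\R^n$ into \emph{cells} by placing $j_{t_J}x$ in a grid with sides $c\,2^{-a-(k-i)s}$, where $c\ll c_0$. Two cells $Q_1,Q_2$ are \emph{partners} if they contain points which have a collision of type $(s,a)$ at some time in $J$. Each cell has $\lesssim1$ partners. By Taylor's formula, all $x\in Q_1$ and $y\in Q_2$ then satisfy
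\begin{equation}\label{partners}
\|z\|_{J,a}\lesssim1\qquad\text{and}\qquad|z^{(k)}|\sim2^{-a}\text{ on }J.
\end{equation}
If $s$ is large, the minimality of $s$ also shows that $y$ is counted by $D^{\tan}_{s,a}(x,t)$.

Let $m_{s,a}(x,t)$ be the density at $\pi_t(x)$ of the projection of the part of $\mu$ lying in the partners of the cell of $x$. Then $m\le\sum m_{s,a}$. For $l\ge1$, let $D'_l$ be the part of $D_{s+l,a}$ which comes from the same partners.

\begin{lemma}\label{l:transversal}
There is $c_1>0$ such that for all $\eta>0$, $l_0\ge\eta s$ and $\Lambda\ge1$,
\[ \E\min\{m_{s,a},\Lambda\}\lesssim_\eta\E\min\{D'_{l_0},\Lambda\}+\Lambda2^{-c_1l_0}. \]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:far}]
Fix $p<p'<1/\beta$. First apply the lemma with $l_0=s+\lceil c_1^{-1}\log\Lambda\rceil$. Since $D'_{l_0}\le D_{s+l_0,a}$, Proposition \ref{p:loss} gives
\[ \Prob(m_{s,a}>\Lambda)\lesssim_\eps2^{\eps s}\Lambda^{-1/\beta+\eps}. \]
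Hence $\E m_{s,a}^{p'}\lesssim_\eps2^{\eps s}$.

Next apply the lemma with $\Lambda=1$ and $l_0=\lceil\eta s\rceil$. For large $s$ we have $D'_{l_0}\le2^{Cl_0}D^{\tan}_{s,a}$. If $\eta$ is small, Proposition \ref{p:gain} gives $\E\min\{m_{s,a},1\}\lesssim2^{-\kappa's}$ for some $\kappa'>0$.

By H\"older's inequality, these two bounds imply that $\E m_{s,a}^p$ decays exponentially in $s$. Sum over the types.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:transversal}]
Fix $J$, partners $Q_1,Q_2$, and $x_0\in Q_1$. Replace each function $x$ by
\[ t\mapsto2^{a+ks}(x-x_0)(t_J+2^{-s}t),\qquad t\in[0,1], \]
and put $\mu_i:=\mu|_{Q_i}/v(s,a)$. This does not change the densities of the projections. By \eqref{partners}, the functions are now bounded in $C^n[0,1]$, and $|z^{(k)}|\sim1$ for $x\in Q_1$ and $y\in Q_2$. \emph{Integrals and $L^1$ norms below are summed over $(J,Q_1,Q_2)$ with weights $|J|v(s,a)/\|\mu\|$.} In this sense $\mu_1$ and $\mu_2$ have mass $\lesssim1$.

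Put $D^*_l:=\max_{0\le b\le l}D_{s+l,a+b}$. Let $\tau=2^{-l}$, and let $\rho\in[\tau,1]$ be dyadic. By \eqref{taylor}, for each single pair of cells,
\begin{equation}\label{light}
(\mu_1+\mu_2)\{y:|(x-y)^{(i)}(t)|\lesssim\rho\tau^{k-i}\text{ for }i\le k\}\lesssim\rho^k\tau^{k(k+1)/2}D^*_l(x,t).
\end{equation}
By Proposition \ref{p:loss}, for every $\eps>0$,
\begin{equation}\label{rare}
\Prob(D^*_l>2^{\eps l})\lesssim_{\eps,\eta}2^{-\eps l/(2\beta)},\qquad l\ge\eta s/2.
\end{equation}

\emph{The weights.} Let $\gamma>0$ be a small constant, fixed at the end. A dyadic interval of length $2^{-l}$, $l\ge l_0$, is \emph{bad} for $x$ if $D^*_l(x,\cdot)>2^{\gamma l/2}$ on it. An interval of length $2^{-l_0}$ is also bad if $D'_{l_0}(x,\cdot)>\Lambda$ on it, or if it contains an endpoint of $[0,1]$. Put
\[ u_l(x,t):=\min\Big\{1,\ \min_{I}\frac{\operatorname{dist}(t,I)}{|I|}\Big\}, \]
where $I$ runs over the bad intervals with $|I|\ge2^{-l}$. This weight is $2^l$-Lipschitz in $t$, and decreases to a limit $u_\infty$ as $l\to\infty$. By \eqref{rare},
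\[ \Prob(u_\infty<1)\lesssim\Prob(D'_{l_0}>\Lambda)+2^{-\gamma l_0/(4\beta)}. \]
So it remains to bound $\E\,u_\infty m_{s,a}$.

Let $\varphi\ge0$ be an even smooth bump on $\R$ with integral one, and put $\varphi_\lambda:=\lambda^{-1}\varphi(\cdot/\lambda)$. For $\delta=2^{-l}$ define
\[ P_l(w):=\prod_{i<k}\varphi_{\lambda_i}(w_i),\qquad\lambda_i:=\delta^{k-i}\ \ (i\le k-2),\qquad\lambda_{k-1}:=\delta^{1+\gamma}, \]
and
\[ I_l:=\iiint u_l(x,t)P_l(\pi_t(x)-\pi_t(y))\,dt\,d\mu_1(x)\,d\mu_2(y). \]
The projections have bounded densities, so $\E\,u_\infty m_{s,a}\le\liminf I_l$.

Since $|z^{(k)}|\sim1$, we have $\int\varphi_{\lambda_{k-1}}(z^{(k-1)}(t))\,dt\lesssim1$. Applying this on each dyadic interval of length $2^{-l_0}$ gives
\[ I_{l_0}\lesssim\E\big[D'_{l_0}\mathbf 1_{\{D'_{l_0}\le\Lambda\}}\big]. \]
As $u_{l+1}\le u_l$, the difference $I_{l+1}-I_l$ is at most the integral defining $I_l$ with $P_l$ replaced by $P_{l+1}-P_l$. It suffices to bound this integral by a fixed positive power of $\delta$. We write $P_{l+1}-P_l$ as a sum of $k$ terms, changing one factor at a time.

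\emph{The last factor.} This term equals
\[ \frac{\Pi(t)}{z^{(k)}(t)}\,\frac d{dt}\Psi\Big(\frac{z^{(k-1)}(t)}{\lambda_{k-1}}\Big), \]
where $\Psi$ is a smooth bump and $\Pi$ is the product of the other factors. Integrate by parts in $t$. Where the $\Psi$ factor is non-zero, the derivative of $u_l\Pi/z^{(k)}$ is $O(\delta^{-k(k+1)/2})$. For each $y$, this happens on a set of length $\lesssim\delta^{1+\gamma}$.

Consider a dyadic interval of length $\delta$. If it is bad for $x$, then $u_l$ vanishes on it. Otherwise, by \eqref{light}, the points $y$ which contribute on it have mass $\lesssim\delta^{k(k+1)/2-\gamma/2}$. Summing over the intervals, the term is $O(\delta^{\gamma/2})$. This completes the proof if $k=1$.

\emph{The other factors.} For $j\le k-2$, the term has the form
\[ \iint\delta^{k-j}\partial_jH(t,\pi_t(y))\,dt\,d\mu_2(y), \]
where $H(t,\cdot)$ is the convolution of $\pi_{t\sharp}(u_l\mu_1)$ with a product of $L^1$-normalised bumps of widths $\sim\lambda_i$. We have $\|H\|_1\lesssim1$, and $|H|\lesssim\delta^{-2\gamma}$ by \eqref{light}.

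Choose a dyadic $\delta_1\sim\delta^{1+2\gamma}$. The bumps are smooth, so at a cost $O(\delta)$ we may discard the frequencies of $H$ outside $\{|\xi_i|\le\delta_1^{i-k}\text{ for all }i\}$. Lemma \ref{l:smoothing} in the appendix, applied at scale $\delta_1$, now bounds the term by $\delta^{c_2-C\gamma}$, where $c_2>0$ depends only on $k$ and $n$. Choose $\gamma$ small.
\end{proof}

\section{Uniform measures}\label{s:entropy}

We prove Propositions \ref{p:loss} and \ref{p:gain} by contradiction. A sequence of counterexamples has a limiting entropy function, and we show that this function obeys a conservation law.

\subsection{The entropy function}

Consider a sequence $N\to\infty$; we pass to subsequences freely. For each $N$ we are given a family with a fixed Lipschitz constant, a normalised measure with $\|\mu\|=2^{-(m+o(1))N}$, and a random pair $(Z,T)\in\R^n\times[0,1]$ whose law is at most $2^{(d+o(1))N}\Prob$. Here $m,d\ge0$ are finite.

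Let $\mathcal C$ be the cone of points $\bx=(\sigma,a_0,\dots,a_{n-1})$ with $0\le a_i-a_{i+1}\le\sigma$ for all $i$. Let $T_\sigma$ be the left endpoint of the dyadic interval of length $2^{-\lfloor\sigma N\rfloor}$ containing $T$. The random variable $V(\bx)$ records $T_\sigma$ and the position of $j_{T_\sigma}Z$ in the dyadic grid with sides $2^{-\lfloor a_iN\rfloor}$.

After conditioning on an event of probability $2^{-o(N)}$, we may assume the following \emph{uniformity}. For any fixed finite list of rational points $\bx$, all atoms of the joint variable formed by the $V(\bx)$ have the same probability up to a factor $2^{o(N)}$.

To arrange this for $L$ joint variables, first pigeonhole so that, for each variable, the atom containing the sample has probability in a fixed dyadic range. This leaves an event of probability $\theta\ge N^{-O(1)}$. Then repeatedly delete any atom which retains less than a fraction $\theta/(2L)$ of its original probability. At most half of the event is lost. Finally let the list grow slowly with $N$.

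If $\bx\le\bx'$ coordinatewise, then $V(\bx')$ determines $V(\bx)$ up to $O(1)$ choices, by \eqref{taylor}. Likewise $V(\bx)$ and $V(\bx')$ together determine $V(\bx\vee\bx')$ up to $O(1)$ choices. So we may assume that
\[ \Phi(\bx):=\lim N^{-1}\Ent(V(\bx)) \]
exists on $\mathcal C$. It is Lipschitz, with partial derivatives in $[0,1]$. Entropy is submodular, so the mixed second derivatives of $\Phi$ are non-positive distributions in the interior of $\mathcal C$. Put $f(r):=\Phi(0,r,\dots,r)$. For every $r\in\R$ we have the trivial bound
\begin{equation}\label{upper}
\Phi(\bx)\le\sigma+f(r)+\sum_i(a_i-r)_+.
\end{equation}

The relative entropy of the law of $(Z,T)$ with respect to $\Prob$ is at most $(d+o(1))N$. By the chain rule it is the sum of a part $(d_1+o(1))N$ for $Z$ and a part $(d_2+o(1))N$ for $T$ given $Z$. Define $u\colon[0,\infty)\to[0,1]$ by $\int_0^\sigma u=\lim N^{-1}\Ent(T_\sigma\mid Z)$. Then
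\begin{equation}\label{data}
f(r)\ge kr-m-d_1,\qquad\partial_\sigma\Phi\ge u(\sigma),\qquad\int_0^\infty(1-u)\le d_2,\qquad d_1+d_2\le d.
\end{equation}

The boxes of Section \ref{s:general} correspond to the half-plane
\[ \bx(s,c):=(s,\,c,\,c-s,\,\dots,\,c-(n-1)s),\qquad s>0,\ c\in\R. \]
From now on, $s$ and $c$ are these real coordinates. The half-plane lies on the boundary of $\mathcal C$. The tangent cone there is $\mathcal K:=\{\bb:b_i-b_{i+1}\le b_\sigma\text{ for all }i\}$.

\begin{lemma}\label{l:lanes}
There are functions $\xi,\chi_0,\dots,\chi_{n-1}$ of $(s,c)$, with values in $[0,1]$, and a sequence $h\to0$ such that at almost every $\bx=\bx(s,c)$,
\begin{equation}\label{tangent}
\Phi(\bx+h\bb)=\Phi(\bx)+h\Big(\xi b_\sigma+\sum_i\chi_ib_i\Big)+o(h),
\end{equation}
locally uniformly in $\bb\in\mathcal K$. Moreover, for every $q$, in the sense of distributions,
\begin{equation}\label{kinetic}
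\sum_{j\ge q}(\partial_s+j\partial_c)\chi_j\le0.
\end{equation}
\end{lemma}

\begin{proof}
Work on a compact part $\Omega$ of the half-plane. Let $\bb$ be a small vector in the interior of $\mathcal K$. First replace $\Phi$ by a very fine mollification, and put $\chi_j^\bb(s,c):=\partial_j\Phi(\bx(s,c)+\bb)$. Define $\xi^\bb$ similarly using $\partial_\sigma$. On the half-plane, $\partial_s+j\partial_c=\partial_\sigma+\sum_i(j-i)\partial_i$. The terms with $i,j\ge q$ cancel, so
\begin{equation}\label{identity}
\sum_{j\ge q}(\partial_s+j\partial_c)\chi_j^\bb=\sum_{j\ge q}\partial_\sigma\partial_j\Phi+\sum_{i<q\le j}(j-i)\partial_i\partial_j\Phi\le0.
\end{equation}
Test this against a cutoff. Since $0\le\chi^\bb_j\le1$, every mixed second derivative of $\Phi$ is bounded in $L^1(\Omega+\bb)$, uniformly in $\bb$ and in the mollification.

It follows that $\|\chi_j^\bb-\chi_j^{\bb'}\|_{L^1(\Omega)}\lesssim|\bb-\bb'|$ if $b_j=b_j'$. In general we can make $b_j=b'_j$ by adding to $\bb'$ a vector $w$ parallel to the half-plane and linear in $\bb-\bb'$. Hence
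\[ \|\chi_j^\bb-\chi_j^{\bb'}(\cdot+w)\|_{L^1(\Omega)}\lesssim|\bb-\bb'|, \]
and the same holds for $\xi^\bb$. Removing the mollification, this estimate and the inequality in \eqref{identity} hold for almost all $\bb,\bb'$.

Translation is continuous in $L^1$. Fixing $\bb'$, letting $\bb\to0$, and then letting $\bb'\to0$, we see that $\chi_j^\bb$ and $\xi^\bb$ converge in $L^1(\Omega)$ as $\bb\to0$ outside a null set. The limits satisfy \eqref{kinetic}. Integrating the gradient along segments gives \eqref{tangent} in $L^1(\Omega)$ for almost every $\bb$. Take a countable dense set of such $\bb$ and a subsequence of $h$, and use that $\Phi$ is Lipschitz.
\end{proof}

By \eqref{data}, we have $\xi\ge u(s)$. The next lemma is where the geometry enters. We use the following planar theorem of Ren and Wang \cite[Theorem 4.1]{RW}. A \emph{$(\delta,t,C)$-set} is a non-empty family $P$ of $\delta$-cubes of which at most $Cr^t\#P$ meet any ball of radius $r\ge\delta$.

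\begin{thm}\label{t:RW}
Given $0<\xi\le1$, $0<t\le2$ and $\eps>0$, there is $\eta>0$ such that the following holds for small $\delta$. Let $P$ be a $(\delta,t,\delta^{-\eta})$-set in a fixed bounded part of $\R^2$. Suppose that each square of $P$ meets a family of dyadic $\delta$-tubes whose slopes form a $(\delta,\xi,\delta^{-\eta})$-set. Then the total number of tubes is at least $\delta^{-\xi-\min\{t,(t+\xi)/2,1\}+\eps}$.
\end{thm}

\begin{lemma}\label{l:order}
At almost every point with $u(s)>0$: if $i<j$ and $\chi_j>0$, then $\chi_i\ge\min\{1,\chi_j+u(s)\}$.
\end{lemma}

\begin{proof}
By iteration we may assume that $j=i+1$. Fix a point where \eqref{tangent} holds, and a small $h$ from that sequence. Move the point by $O(h)$ to a point $\bx=(\sigma,a_0,\dots,a_{n-1})$ with $a_i-a_j=\sigma$ and all other consecutive differences at most $\sigma-2h$. After a change of size $o(h)$, we may assume that $h$ and $\bx$ are rational. Put $\delta=2^{-hN}$.

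Condition on an atom of $V(\bx)$, and fix a solution $x_0$ in it. Put
\begin{gather*}
X=2^{a_iN}(Z-x_0)^{(i)}(T_\sigma),\qquad Y=2^{a_jN}(Z-x_0)^{(j)}(T_\sigma),\\
\tau=2^{\sigma N}(T-T_\sigma).
\end{gather*}
By Taylor's formula, $2^{a_iN}(Z-x_0)^{(i)}(T)=X+\tau Y+O(\delta)$.

Now use uniformity and \eqref{tangent} three times. Below, $o(1)$ refers to $N\to\infty$ and then $h\to0$.
\begin{itemize}
\item The variables $V(\bx+re_i+re_j)$, $0\le r\le h$, show that the $\delta$-squares occupied by $(X,Y)$ form a $(\delta,t,\delta^{-o(1)})$-set with $t=\chi_i+\chi_j$.
\item The variables $V(\bx+he_i+he_j+re_\sigma)$ show that, over each square, the values of $\tau$ form a $(\delta,\xi,\delta^{-o(1)})$-set.
\item The variable $V(\bx+he_i+he_\sigma)$ shows that $(\tau,X+\tau Y)$ takes at most $\delta^{-\xi-\chi_i-o(1)}$ values at resolution $\delta$.
\end{itemize}
Theorem \ref{t:RW} gives $\chi_i\ge\min\{t,(t+\xi)/2,1\}$. Since $\chi_j>0$, this means that $\chi_i\ge\min\{1,\chi_j+\xi\}$.
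\end{proof}

\subsection{Two lower bounds}

Put
\[ G(s,c):=\Phi(\bx(s,c))-s-\sum_{i<k}(c-is). \]

\begin{lemma}\label{l:sharp}
For all $s\ge0$ and $c\in\R$, we have $G(s,c)\ge-m-(\beta+1)d$.
\end{lemma}

\begin{proof}
Put $y_i=\chi_i-1$ for $i<k$, and $y_j=\chi_j$ for $j\ge k$. Then
\[ \partial_cG=\sum_iy_i,\qquad\partial_sG=\xi-1-\sum_iiy_i. \]
Let $e=\sum_{j\ge k}y_j$ and $e'=\sum_{i<k}|y_i|$. We first claim that, for a constant $\theta\in[0,1]$, almost everywhere
\begin{equation}\label{bilinear}
\sum_{i<k\le j}(j-i)|y_i|y_j\le(1-u)\beta\,(\theta e+(1-\theta)e').
\end{equation}
We may assume that $e,e'>0$. Then all $|y_i|\le1-u$, by Lemma \ref{l:order}. By homogeneity and bilinearity, it suffices to consider $u=0$ and $|y_i|\in\{0,1\}$. The left side is then at most $ee'(n-\lambda)$, where $\lambda=(e+e')/2$. If $k\le n/2$, then $e'\le k$ and $ee'\le\lambda^2$ give
\[ ee'(n-\lambda)=ee'(n-2k)+ee'(2k-\lambda)\le k(n-2k)e+k^2\lambda. \]
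The coefficients of $e$ and $e'$ on the right sum to $\beta$. The case $k>n/2$ is symmetric, with $n-k$ in place of $k$. This proves \eqref{bilinear}.

For $\eps>0$, put $\mathcal Z(s)=\frac12\int e^{-G(s,c)/\eps-|c|}\,dc$. Let $w(s,\cdot)$ be the probability density proportional to the integrand, and let $\langle\cdot\rangle$ denote the corresponding average. Put $\rho=\eps\mathcal Z'/\mathcal Z=-\langle\partial_sG\rangle$. Integration by parts gives $\langle\partial_cG\rangle=O(\eps)$, that is, $\langle e'\rangle=\langle e\rangle+O(\eps)$. Also
\[ \eps(\partial_s+j\partial_c)w=-w\Big(\xi-1+\sum_i(j-i)y_i+\rho+O(\eps)\Big). \]

Test \eqref{kinetic}, with $q=k$, against $w$. The products $y_iy_j$ with $i,j\ge k$ cancel. Using $\xi\ge u$ and \eqref{bilinear}, we obtain
\[ \eps\frac d{ds}\langle e\rangle\le-X\langle e\rangle+O(\eps),\qquad X:=\rho-(\beta+1)(1-u). \]
On the other hand, the formula for $\partial_sG$ gives $X\le n\langle e\rangle$. So for every $\eta>0$,
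\[ X=\frac{X\langle e\rangle}{\langle e\rangle+\eta}+\frac{X\eta}{\langle e\rangle+\eta}\le-\eps\frac d{ds}\log_e(\langle e\rangle+\eta)+O(\eps/\eta)+n\eta \]
in the sense of distributions. Integrate in $s$, let $\eps\to0$, and then let $\eta\to0$. This yields
\[ G(s,c)\ge\inf G(0,\cdot)-(\beta+1)\int_0^s(1-u). \]
Now apply \eqref{data}.
\end{proof}

\begin{lemma}\label{l:hopf}
If $d=0$, then $\partial_\sigma\Phi=1$, and
\[ \Phi(\bx(s,c))=s+\min_r\Big\{f(r)+\sum_i(c-is-r)_+\Big\}. \]
\end{lemma}

\begin{proof}
Now $u=\xi=1$. By Lemma \ref{l:order}, the vector $\chi$ is a \emph{staircase}: $\chi_j(1-\chi_i)=0$ for $i<j$. A staircase with $\sum\chi_i=\lambda$ has $\sum i\chi_i=B(\lambda)$, where $B$ is convex and has slope $j$ on $[j,j+1]$. We claim that $U(s,c):=\Phi(\bx(s,c))-s$ is a viscosity supersolution of $\partial_sU+B(\partial_cU)=0$.

Suppose that $\phi$ is smooth and $U-\phi$ has a strict local minimum at a point with $s>0$. Let $w$ be the probability density proportional to $\zeta e^{-(U-\phi)/\eps}$, where $\zeta$ is a cutoff equal to one near that point. Let $\bar\chi$ be a limit of the $w$-averages of $\chi$ as $\eps\to0$. Since $\int\nabla w=0$, at the minimum we have
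\[ \partial_c\phi=\sum\bar\chi_i,\qquad\partial_s\phi=-\sum i\bar\chi_i. \]

Testing \eqref{kinetic} against $\eps w$ gives
\[ \limsup_{\eps\to0}\int\sum_{j\ge q}\sum_i(j-i)\chi_j(\chi_i-\bar\chi_i)\,w\le0. \]
The terms with $i\ge q$ cancel in the limit. For $i<j$ we have $\chi_i\chi_j=\chi_j$. Therefore
\[ \sum_{i<q\le j}(j-i)\bar\chi_j(1-\bar\chi_i)\le0 \]
for every $q$. So $\bar\chi$ is a staircase, and $\partial_s\phi+B(\partial_c\phi)=0$. This proves the claim.

Fix $(s_1,c_1)$, and let $L$ be the minimum in the statement at this point. The function
\[ U_0(s,c):=L-\sum_i(c_1-i(s_1-s)-c)_+,\qquad s\le s_1, \]
solves the equation almost everywhere. Since $B$ is convex, $U_0$ is a viscosity subsolution. Also $U_0(0,\cdot)\le f$. The comparison principle for Lipschitz sub- and supersolutions \cite{Is} gives $U(s_1,c_1)\ge U_0(s_1,c_1)=L$. The reverse inequality is \eqref{upper}.
\end{proof}

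\subsection{Proofs of the two propositions}

Here $s$ and $a$ are again the integers of Section \ref{s:general}, and $v=v(s,a)$. We use cells as in Section \ref{s:details}. We write $(s_1,c_1)$ for the limit of $(s,a+ks)/N$.

\begin{proof}[Proof of Proposition \ref{p:loss}]
Each box meets $\lesssim1$ cells. So it suffices to prove the estimate with $D_{s,a}(x,t)$ replaced by $\mu(Q)/v$, where $Q$ is the cell of $x$.

Suppose that this fails, and put $N=s+|a|$. By pigeonholing, there is a sequence of examples in which the cells with $\mu(Q)=2^{(\lambda+o(1))N}v$ form a set of probability $2^{-(d+o(1))N}$, where $\lambda>\beta d$. Since $v\le\mu(Q)\le\|\mu\|\le1$, the numbers $\lambda,d,m$ are finite. Let $(Z,T)$ have the law $\Prob$ conditioned on this set.

The number of pairs $(J,Q)$ involved is at most $2^s2^{-(d+m+\lambda-o(1))N}/v$. So $G(s_1,c_1)\le-d-m-\lambda$. Lemma \ref{l:sharp} now gives $\lambda\le\beta d$, a contradiction.
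\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gain}]
If the claim fails, there is a sequence with $N=s\to\infty$ and $\E\min\{D^{\tan}_{s,a},1\}\ge2^{-o(N)}$. Thus $s_1=1$. The expectation is at most
\[ \|\mu\|^{-1}\sum|J|\,\mu(Q_1)\min\{\mu(Q_2)/v,1\}, \]
where the sum is over the cells $Q_1,Q_2$ which contain a pair $x,y$ counted by $D^{\tan}_{s,a}$. For fixed $\eps>0$, three kinds of terms contribute an exponentially small amount:
\begin{itemize}
\item those with $\mu(Q_2)\le2^{-\eps N}v$;
\item those with $\mu(Q_1)\le2^{-\eps N}\mu(Q_2)$;
\item those with $\mu(Q_1)\ge2^{\eps N}v$, by Proposition \ref{p:loss}.
\end{itemize}
So the terms in which both masses equal $2^{o(N)}v$ contribute $2^{-o(N)}$.

Choose such a triple $(J,Q_1,Q_2)$ with probability proportional to $|J|\mu(Q_1)$. Then choose $T\in J$ uniformly, and $Z\in Q_1$ and $Z'\in Q_2$ according to $\mu$. The laws of $(Z,T)$ and $(Z',T)$ are at most $2^{o(N)}\Prob$. So $d=0$, and counting cells gives
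\begin{equation}\label{critical}
G(1,c_1)\le-m.
\end{equation}

Before arranging uniformity, pigeonhole so that $|(Z-Z')^{(i)}(T_1)|=2^{-(b_i+o(1))N}$, where very large $b_i$ are treated as infinite. We have $b_i\ge c_1-i$ for all $i$, with equality for some $i>k$. Let $\nu>k$ be the largest index with equality. For small $h>0$, put
\[ (\sigma,\mathbf a):=\bx(1-h,\,c_1-\nu h). \]
Then $a_\nu=b_\nu$, and $a_i<b_i$ for $i\ne\nu$. We claim that
\begin{equation}\label{label}
\Phi(1,\mathbf a+he_{\nu-1})\ge\Phi(1,\mathbf a)+h.
\end{equation}

Fix a small $\eta>0$. Let $W$ record $V(\bx(1-h,c_1-\nu h+\eta))$ for both $Z$ and $Z'$. Given $T_\sigma$ and either one of $Z,Z'$, it takes $2^{O(\eta N)}$ values. Let $Y$ record $Z^{(\nu-1)}(T_1)$ at resolution $2^{-(a_{\nu-1}+h)N}$. Since $a_{\nu-1}+h\le b_{\nu-1}$, it also locates $Z'^{(\nu-1)}(T_1)$ at this resolution, up to a factor $2^{o(N)}$.

Resample $Z$ and $Z'$ so that they are conditionally independent given $(T_1,W,Y)$. By the choice of $W$, the function $(Z-Z')^{(\nu)}$ still has size $2^{-(a_\nu+o(1))N}$ throughout the interval determined by $T_\sigma$. So $(Z-Z')^{(\nu-1)}$ is monotone there. It is also at most $2^{-(a_\nu+1-o(1))N}$ in absolute value at $T_1$. Hence $(Z,Z',W)$ determines $T_1$ up to $2^{o(N)}$ choices. Writing $\mathrm I$ for mutual information,
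\begin{align*}
\Ent(T_1\mid W)-o(N)&\le\mathrm I(T_1;Z,Z'\mid W)\\
&\le\mathrm I(T_1;Z\mid W)+\mathrm I(T_1;Z'\mid W)+\mathrm I(Z;Z'\mid T_1,W).
\end{align*}
As $d=0$, each of $\Ent(T_1\mid W)$, $\Ent(T_1\mid Z,W)$ and $\Ent(T_1\mid Z',W)$ equals $(h+O(\eta))N$. The last term above is at most $\Ent(Y\mid T_1,W)$. So $\Ent(Y\mid T_1,W)\ge(h-O(\eta))N$, and \eqref{label} follows as $\eta\to0$.

Let $r$ be any minimiser in Lemma \ref{l:hopf} at the point $(\sigma,\mathbf a)$. Comparing \eqref{label} with \eqref{upper}, we find that
\begin{equation}\label{minimiser}
r\le a_{\nu-1}\le a_k.
\end{equation}
The formula in Lemma \ref{l:hopf} can be written as
\[ G(1-h,c_1-\nu h)+m=\min_r\Big\{(f(r)-kr+m)+\sum_{i\ge k}(a_i-r)_++\sum_{i<k}(r-a_i)_+\Big\}, \]
and all three terms are non-negative. By \eqref{critical}, the left side tends to zero as $h\to0$. By \eqref{minimiser}, the minimisers then tend to $r_1:=c_1-k$, and $f(r_1)=kr_1-m$.

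But $a_k<r_1<a_{k-1}$ for small $h>0$. So all three terms vanish at $r_1$, and $r_1$ is a minimiser. This contradicts \eqref{minimiser}.
\end{proof}

\section{Further results}

\subsection{Sharpness}\label{s:example}

\begin{proof}[Proof of Theorem \ref{main1}(b)]
Consider the \emph{bad planes}
\[ W_\theta:=\{x:x^{(i)}(\theta)=0\text{ for }i<n-k\}, \]
which have dimension $k$. Suppose that $|t-\theta|\le\alpha\le1$. We claim that
\begin{equation}\label{plate}
\big|\pi_t\big((W_\theta\cap B(0,C))+B(0,C\alpha^n)\big)\big|\lesssim_C\alpha^\beta.
\end{equation}
Multiply the $l$th coordinate of $\R^k$ by $\alpha^l$ for $0\le l<k$. By Taylor's formula at $\theta$, the image then lies within $O(\alpha^n)$ of a parallelepiped with edges of length $O(\alpha^i)$, $n-k\le i<n$. The sum of these exponents is $\beta+k(k-1)/2$. Undoing the change of coordinates gives \eqref{plate}.

Choose an interval $I$ and linear coordinates $\R^k\times\R^{n-k}$ in which each $W_\theta$, $\theta\in I$, is the graph of a matrix $A_\theta$ of bounded norm. For large $m$, put $\alpha_m=2^{-m}/\log m$. Divide the integers in $(2^m,2^{m+1}]$ into blocks of length $2nm$, leaving a remainder. There are $\sim2^m/m$ blocks, and $\sum_m\alpha_m2^m/m=\infty$. So we can assign a point $\theta\in I$ to each block in such a way that the intervals $[\theta-\alpha_m,\theta+\alpha_m]$ cover every point of $I$ infinitely often.

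Let $\theta_j$ be the point assigned to the block containing $j$, or any point of $I$ if there is no such block. Let $E$ be the compact set of all sums
\[ \sum_{j\ge1}2^{-j}(q_j,A_{\theta_j}q_j)+\sum_{m\ge m_0}d_m2^{-2^m}e_n,\qquad q_j\in\{0,1\}^k,\quad d_m\in\{0,\dots,2^\beta-1\}, \]
where $m_0$ is large. Let $\mu$ be the law of the sum when the digits are independent and uniform.

Suppose that $2^{-2^{m+1}}\le r<2^{-2^m}$. A ball of radius $r$ determines, up to $O(1)$ choices, first the digits $q_j$ with $2^{-j}\ge r$, and then the digits $d_{m_0},\dots,d_m$. So
\[ \mu(B(x,r))\lesssim r^k2^{-\beta m}\sim h_\beta(r). \]
Thus $\cH^{h_\beta}(E)>0$. If $n\ge3$, then $\beta\ge2$, and $\mu$ has finite $k$-energy.

Now consider a block $(j,j+2nm]$ with assigned point $\theta$. The set $E$ is covered by $\lesssim2^{kj}2^{\beta m}$ translates of the set in \eqref{plate}, taken with $\alpha=\alpha_m$ and scaled by $2^{-j}$. Hence
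\[ |\pi_t(E)|\lesssim(2^m\alpha_m)^\beta=(\log m)^{-\beta},\qquad|t-\theta|\le\alpha_m. \]
For every $t\in I$, this holds for arbitrarily large $m$.
\end{proof}

\subsection{Circles}

\begin{proof}[Proof of Corollary \ref{cor1}]
Arcs of circles solve the equation $x'''=3x'(x'')^2/(1+(x')^2)$. Near a given circle, the centre and radius are smooth coordinates on the space of solutions. After a cutoff and a rescaling, they therefore fall under Definition \ref{d:family} with $(n,k)=(3,1)$.

Fix $q_0>3$, and put $p=1/(q_0-1)<1/2$. Let $\lambda>0$ and $\phi\ge0$. Choose a maximal $\delta$-separated set of radii in $\{M_\delta\phi>\lambda\}$, and for each of them a centre at which the average exceeds $\lambda$. Let $\mu$ give mass $\delta$, uniformly distributed, to the $10\delta$-ball around each of these points in $\R^3$. Then $\eps_j\lesssim\min\{1,(2^j\delta)^{-2}\}$, so $\sum\eps_j^p\lesssim\log(1/\delta)$.

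Let $g$ be the $\mu$-integral of arc length measure on the circles. Split the parameter space into small balls, and each circle into boundedly many arcs. The corresponding pieces of $g$ have supports of bounded overlap. Theorem \ref{main2} gives $\|g\|_{1+p}^{1+p}\lesssim\|\mu\|\log(1/\delta)$. Also $\int\phi g\gtrsim\lambda\|\mu\|$. By H\"older's inequality,
\[ |\{M_\delta\phi>\lambda\}|\lesssim\|\mu\|\lesssim(\log1/\delta)^{q_0-1}\lambda^{-q_0}\|\phi\|_{q_0}^{q_0}. \]
Interpolate with the trivial $L^\infty$ bound, and take $q_0$ close to $3$. For the statement about $K$, let $\phi$ be the indicator of its $\delta$-neighbourhood.
\end{proof}

\appendix

\section{A smoothing estimate}

We keep the notation and the summation convention from the proof of Lemma \ref{l:transversal}. In particular, there is one function $H$ for each pair of cells.

\begin{lemma}\label{l:smoothing}
There is $c_2>0$ with the following property. Let $\delta\le2^{-\eta s}$ be dyadic. Suppose that $|H|\le1$, and that each $H(t,\cdot)$ has Fourier support in $\{\xi\in\R^k:|\xi_i|\le\delta^{i-k}\text{ for all }i\}$. Then for $0\le j\le k-2$,
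\[ \Big|\iint\delta^{k-j}\partial_jH(t,\pi_t(y))\,dt\,d\mu_2(y)\Big|\lesssim_\eta\delta^{c_2}(1+\|H\|_1). \]
\end{lemma}

The proof uses decoupling for the cone over the moment curve. This follows from the theorem of Bourgain, Demeter and Guth \cite{BDG} by the iteration of Pramanik and Seeger; see \cite[\S4]{BGHS}.

\begin{thm}\label{t:dec}
Let $d\ge2$, $P=d(d+1)$ and $\Gamma(t)=(1,t,\dots,t^d/d!)$. Partition $[0,1]$ into intervals $I$ of length $\rho$, and let $R>0$. Suppose that $g_I\in L^P(\R^{d+1})$ has Fourier support in
\[ \Big\{\sum_{i=0}^d\xi_i\Gamma^{(i)}(t_I):|\xi_0|\sim R,\ |\xi_i|\lesssim R\rho^i\Big\}. \]
Then $\|\sum_Ig_I\|_P\lesssim_\eps\rho^{-1/2+1/P-\eps}(\sum_I\|g_I\|_P^P)^{1/P}$.
\end{thm}

\begin{proof}[Proof of Lemma \ref{l:smoothing}]
We use induction on $j$. Let $c\le1$ be an exponent which works for all smaller indices, with $c=1$ if $j=0$. Put $M=\delta^{-c/2}$, and choose a dyadic $K\sim M^{1/(k+2)}$.

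Split $\delta^{k-j}\partial_jH$ using smooth frequency cutoffs. For $i<j$, the part where $|\xi_i|\gtrsim\delta^{i-k}/M$ has the form $\delta^{k-i}\partial_iH_i$, where the $L^1$ and $L^\infty$ norms of $H_i$ are at most $O(M)$ times those of $H$. It is acceptable by induction. The part where $|\xi_j|\lesssim\delta^{j-k}K^{-1/10}$ is $O(K^{-1/10})$ pointwise. The rest is a sum of $O(\log K)$ functions $\tilde H$ such that $\|\tilde H\|_q\lesssim\|H\|_q$ for all $q$, and on the Fourier support
\[ |\xi_i|\lesssim\delta^{i-k}/M\ \ (i<j),\qquad|\xi_j|\sim\delta^{j-k}/M', \]
for some dyadic $1\le M'\le K^{1/10}$. Fix one of them.

Divide $[0,1]$ into dyadic intervals of length $\tau=K\delta$. On each of them, discard the curves $y$ with $D^*_{\log1/\tau}>K^{1/10}$. By \eqref{rare}, this costs a negative power of $K$. Rescale the interval to unit length, dividing $y$ by $\tau^k$ and $\mu_2$ by $\tau^{k(k+1)/2}$. Lebesgue measure on $\R^k$ is scaled by the same factor as $\mu_2$.

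Group the curves according to the unit cube containing $\pi_0(y)$, and fix one group. After we subtract a polynomial of degree less than $k$, its curves are bounded in $C^k$ and satisfy $|y^{(k+1)}|\lesssim\tau$. The frequencies of $\tilde H$ now satisfy $|\xi_i|\le K^{k-i}$ for all $i$, and $|\xi_i|\lesssim1/K$ for $i<j$. Also $\tau K^k\lesssim1/K$. So, with an error $O(1/K)$, we may replace $y$ by its Taylor polynomial of degree $k$, and freeze the first $j$ arguments of $\tilde H(t,\cdot)$ at any point $w'$ of the unit cube.

Put $d=k-j\ge2$, and let $\mathbf y=(y^{(j)}(0),\dots,y^{(k)}(0))\in\R^{d+1}$. The time integral has become
\[ g(\mathbf y):=\int_0^1\tilde H\big(t,w',\Gamma(t)\cdot\mathbf y,\dots,\Gamma^{(d-1)}(t)\cdot\mathbf y\big)\,dt. \]
Let $\psi$ be a Schwartz function with $|\psi|\ge1$ on the bounded range of $\mathbf y$ and with Fourier support in the unit ball. Split the integral over intervals $I$ of length $\rho=M'/K$, and multiply each piece by $\psi$. Taylor expansion of $\Gamma$ at $t_I$ shows that the pieces satisfy the hypothesis of Theorem \ref{t:dec}, with $R=K^d/M'$. Together with H\"older's inequality in $t$, the theorem gives
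\[ \|\psi g\|_P^P\lesssim_\eps\rho^{P/2-\eps}\int_0^1\!\!\int|\tilde H(t,w',w)|^P\omega(w)\,dw\,dt, \]
where $\omega$ is a rapidly decaying weight.

The curves of the group for which $\mathbf y$ lies in a given ball of radius $K^{-d}$ can be split into $O(K^{dj})$ sets of the form \eqref{light}, with $K^{-d}$ as the width parameter. So they have mass $\lesssim K^{1/10}K^{-d^2}$. Since $\psi g$ has frequency $\lesssim K^d$,
\[ \int|g|^P\,d\mu_2\lesssim K^{1/10+d}\|\psi g\|_P^P. \]
Now $\rho\le K^{-9/10}$ and $d\ge2$, so $K^{1/10+d}\rho^{P/2-\eps}\le K^{-1/2}$ for small $\eps$.

Average over $w'$, and sum over the groups, the intervals and the pairs of cells. By H\"older's inequality and $\|\tilde H\|_P^P\lesssim\|H\|_1$, the total is $\lesssim K^{-1/(2P)}\|H\|_1^{1/P}$. This completes the induction.
\end{proof}

\end{document}
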